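\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Di}{Div}
\DeclareMathOperator{\re}{Re}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Bb}{\mathbf{b}}
\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bf}{\mathbf{f}}
\newcommand{\Bj}{\mathbf{j}}
\newcommand{\Bn}{\mathbf{n}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bw}{\mathbf{w}}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\BD}{\mathbf{D}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\BI}{\mathbf{I}}
\newcommand{\BR}{\mathbf{R}}
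\newcommand{\BT}{\mathbf{T}}
\newcommand{\Bpsi}{\boldsymbol{\psi}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\jx}{\langle\xi\rangle}

\begin{document}

\title[Stability of solitary viscous surface waves]
{Asymptotic stability of solitary viscous surface waves and of film flow down an infinite inclined plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a horizontally infinite layer of incompressible viscous fluid on a horizontal or inclined plane in dimension $N\geq2$, under gravity and surface tension. We prove that the small solitary traveling waves of Leoni--Tice and Koganemaru--Tice are asymptotically stable solutions of the free boundary Navier--Stokes equations. The perturbations are small in an $L_2$-Sobolev space, with no weight or low-frequency condition. Without forcing, the same theorem gives the nonlinear stability of the Nusselt film flow on the whole plane. For inclinations of at least $11^\circ$ and strong surface tension, the critical Reynolds number of Benjamin and Yih is the exact threshold between nonlinear stability and instability. The proof uses the exponential stability of the Stokes system without gravity to reduce the problem to a scalar viscous conservation law.
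\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the stability of solitary traveling waves on the free surface of a viscous incompressible fluid of finite depth in $\R^N$, $N\geq2$. Such waves were first constructed by Leoni and Tice \cite{LT}: a small, spatially decaying force or surface stress moving at a constant nonzero speed sustains a wave that moves with it. Their theory is time independent. To our knowledge, it has remained open whether nearby solutions of the evolution problem exist globally and approach the wave. We prove that they do when surface tension is present. The bottom may be inclined, so that the case of zero forcing covers a film falling down an infinite plane.

We formulate the problem in units in which the density, the viscosity, and the undisturbed depth equal $1$, and in a frame moving with velocity $\gamma\Be_1$. The fluid occupies
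\[
\Omega(t)=\{(x,Y)\mid x\in\R^{N-1},\ 0<Y<h(x,t)\},\qquad h=1+\eta.
\]
The velocity $\Bv$, the pressure $\pi$, and the elevation $\eta$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
(\pa_t-\gamma\pa_1+\Bv\cdot\nabla)\Bv-\Di\BT(\Bv,\pi)&=\ka\Be_1-g\Be_N+\Bf_e&&\text{in $\Omega(t)$,}\\
\di\Bv&=0&&\text{in $\Omega(t)$,}\\
\BT(\Bv,\pi)\Bn&=\sigma H(\eta)\Bn+\BT_e\Bn&&\text{on $Y=h$,}\\
(\pa_t-\gamma\pa_1)\eta&=\Bv\cdot\Bn&&\text{on $Y=h$,}\\
\Bv&=0&&\text{on $Y=0$.}
\end{aligned}\right.
\end{equation}
Here $\BT(\Bv,\pi)=\BD(\Bv)-\pi\BI$, $\BD(\Bv)=\nabla\Bv+(\nabla\Bv)^{\mathsf T}$, $\Bn=(-\nabla'\eta,1)$, and $H(\eta)=\di'(\nabla'\eta/|\Bn|)$. A prime marks horizontal components or derivatives. The force $\Bf_e(x,Y)$ and the symmetric stress $\BT_e(x,Y)$ are given, $\sigma>0$ is the surface tension, and $g>0$, $\ka\in\R$ are the components of gravity. For a plane inclined at the angle $\theta$ one has $\ka=g\tan\theta$.

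Put $\phi(y)=y-y^2/2$ and $U=\ka\phi$. Without forcing, \eqref{NS} has the \emph{Nusselt solution} $\Bv=U(Y)\Be_1$, $\eta=0$. Its Reynolds number is $\mathrm{R}=U(1)=\ka/2$.

We transform \eqref{NS} to the layer $\Omega=\R^{N-1}\times(0,1)$, with top $\Gamma$ and bottom $S$. As in \cite{LT,KT}, define $Z=(\Bu,p,\eta)$ by
\begin{equation}\label{ansatz}
\Bv(x,hy,t)=h^2U(y)\Be_1+\Bu(x,y,t),\quad \pi(x,hy,t)=gh(1-y)+p(x,y,t).
\end{equation}
Then \eqref{NS} becomes (see the appendix)
\begin{equation}\label{flat}
\CL Z=\CN(Z),\qquad \Bu|_S=0.
\end{equation}
With $\pa_U=\pa_t+(U-\gamma)\pa_1$, the four components of the linear part are
\begin{align*}
\CL_1Z&=\pa_U\Bu-\Di\BT(\Bu,p)+\ka\big[y(\pa_U-\Delta)\eta+(1-y)u_N\big]\Be_1+\nabla(g\eta-\ka y\pa_1\eta),\\
\CL_2Z&=\di\Bu+\ka y\pa_1\eta,\\
\CL_3Z&=\BT(\Bu,p)\Be_N|_\Gamma-\sigma(\Delta\eta)\Be_N,\\
\CL_4Z&=\pa_t\eta+(\ka/2-\gamma)\pa_1\eta-u_N|_\Gamma.
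\end{align*}
The second and fourth nonlinear terms are
\begin{align*}
\CN_2&=-\di\BG-\ka(h^2-1)y\pa_1\eta,\qquad \BG=(\eta\Bu',-y\nabla'\eta\cdot\Bu'),\\
\CN_4&=-\tfrac\ka2(h^2-1)\pa_1\eta-\Bu'|_\Gamma\cdot\nabla'\eta.
\end{align*}
To describe the others, let $a,b$ stand for polynomials in $y$ whose coefficients are smooth functions of $(\eta,\nabla\eta)$ near $0$, where $a$ vanishes at $(\eta,\nabla\eta)=0$. The components of $\CN_1-\Bf_e(x,hy)$ are finite sums of terms
\begin{equation}\label{N1}
\begin{aligned}
&aX,&&X\in\{\pa_t\Bu,\Bu,\nabla\Bu,\nabla^2\Bu,\nabla p,\pa_t\eta,\nabla\eta,\nabla^2\eta\},\\
&bW\nabla\Bu,&&W\in\{\Bu,\nabla^2\eta,\pa_t\eta\}.
\end{aligned}
\end{equation}
Those of $\CN_3$ are finite sums of terms
\begin{equation}\label{N3}
b\,\BT_e(x,h)\quad\text{and}\quad aX,\qquad X\in\{\nabla\Bu|_\Gamma,\nabla\eta,\nabla^2\eta\},
\end{equation}
and $\nabla^2\eta$ occurs only in the $N$th component of $\CN_3$. Conservation of mass reads
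\begin{equation}\label{mass}
\pa_t\eta+c_*\pa_1\eta+\pa_1P(\eta)+\di'(h\bar\Bu)=0,
\end{equation}
where $c_*=\ka-\gamma$, $P(\eta)=\ka(\eta^2+\eta^3/3)$, and $\bar\Bu=\int_0^1\Bu'\,dy$.

We next review earlier work and explain the ideas of the proof. The relevant results concern three kinds of steady solutions.

\emph{The state of rest.} For $\ka=0$ and no forcing, Beale \cite{Beale81,Beale84} proved local solvability and, with surface tension, global solvability for small data. Decay rates are due to Beale and Nishida \cite{BN}. For zero surface tension see Guo and Tice \cite{GT} and Wang \cite{Wang}. Saito \cite{Saito} treated the layer without gravity and surface tension in the maximal $L_p$-$L_q$ regularity class.

\emph{Traveling waves.} The construction of \cite{LT} was extended to slightly inclined planes by Koganemaru and Tice \cite{KT}, and to several layers and to stationary waves by Stevenson and Tice \cite{ST1,ST2}. The stability results we know concern spatially periodic waves in models without inertia: Nguyen and Tice \cite{NT} treat Darcy flow, and Banihashemi and Nguyen \cite{BaN} treat large waves in Stokes flow. Periodicity removes the long waves, which are the main difficulty here.

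\emph{Falling films.} Benjamin \cite{Benjamin} and Yih \cite{Yih} found that long waves on the Nusselt flow are linearly damped if $\mathrm{R}<\frac54\cot\theta$, that is, if $2\ka^2<5g$, and grow if $2\ka^2>5g$. Nonlinear stability under periodic perturbations was proved for sufficiently weak shear by Nishida, Teramoto, and Win \cite{NTW} for $N=2$ and by Tice \cite{Tice} for $N=3$. Closest to our result on films is that of Uecker \cite{Uecker}, who obtained self-similar decay for $N=2$ and spatially localized data, assuming spectral stability. We treat all dimensions and unweighted data, and we verify spectral stability up to the critical Reynolds number in a range of parameters.

Let $(\Bw,q,\zeta)$ be a perturbation of a wave $(\Bu_*,p_*,\eta_*)$. Viscosity makes $\Bw$ and $\nabla\zeta$ square integrable in time, but not $\zeta$. The equations contain terms such as $\zeta\nabla^2\Bu_*$, which are linear in $\zeta$ and whose coefficients do not decay in time. For $N=2,3$ no Hardy or Sobolev inequality bounds them by $\nabla\zeta$. On an incline there are also the terms $\pa_1(\zeta^2)$ and $\pa_1(\eta_*\zeta)$, and $\eta_*$ need not lie in $L_2$.

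Our starting point is the key idea of Saito \cite{Saito}, which builds on Abels \cite{Abels}. Although $\Omega$ is unbounded, the Stokes system without gravity is exponentially stable there, so its maximal regularity estimate is uniform in time. With gravity the full system is no longer exponentially stable. However, the estimate still determines the velocity in terms of the elevation, uniformly down to zero frequency. We deduce that the flux obeys the linear form $\bar\Bu=-\BA\nabla'\eta$ of Benney's long-wave law \cite{Benney}, with an error bounded by the data alone. This turns \eqref{mass} into a scalar viscous conservation law. Its long waves drift past the solitary wave with speed $c_*\neq0$. A monotone weight, in the manner of Kato \cite{Kato} and Goodman \cite{Goodman}, then shows that $\zeta$ is square integrable in time \emph{locally in space}, which is what the terms above require.

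The plan is as follows. Section 2 fixes the notation and states the results. Section 3 treats the Stokes system without gravity and some products. Section 4 studies the full resolvent problem, and Section 5 derives the linear estimates from it. Section 6 proves the stability theorem. Section 7 verifies its spectral hypothesis and proves instability above the threshold.

\section{Notation and main results}
\subsection{Notation}
Fix an integer $s>(N-1)/2$. We write $H^l=H^l(\R^{N-1})$ and $\jx=(1+|\xi|^2)^{1/2}$, and $\langle D\rangle$ is the corresponding Fourier multiplier in $x$. For $j=0,1,2$ let $\CH^j=\{f\mid\langle D\rangle^sf\in H^j(\Omega)\}$. The space $\CH^{-1}$ is defined in the same way from the dual of $\{f\in H^1(\Omega)\mid f|_\Gamma=0\}$. Thus
\begin{equation}\label{divG}
\|\di\BG\|_{\CH^{-1}}\leq\|\BG\|_{\CH^0}\quad\text{for every $\BG\in\CH^1$ with $G_N|_S=0$.}
\end{equation}
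For a Hilbert space $B$ we abbreviate $L_2((0,T),B)$ and $H^\alpha((0,T),B)$ to $L_2B$ and $H^\alpha B$. The space $H^{1/4}B$ carries the norm of restriction from $\R$. We always take $T\geq1$, and constants $C$ are independent of $T$. Let $Q_j=j+(0,1)^{N-1}$ for $j\in\mathbb Z^{N-1}$.

The space of initial data is $\X=\{(\Bu,\eta)\in\CH^1\times H^{s+2}\mid\Bu|_S=0\}$. The solution space $\E_T$ consists of those $Z=(\Bu,p,\eta)$ with $\Bu|_S=0$ for which
\begin{align*}
D_T(Z)&=\|\Bu\|_{H^1\CH^0\cap L_2\CH^2}+\|p\|_{L_2\CH^1}+\|(\pa_t\eta,\nabla\eta)\|_{L_2H^{s+3/2}},\\
\|Z\|_{\E_T}&=D_T(Z)+\sup_{0\leq t\leq T}\|(\Bu,\eta)(t)\|_\X+\sup_j\|\eta\|_{L_2(Q_j\times(0,T))}
\end{align*}
are finite. The space $\F_T$ of right-hand sides $F=(\Bf,r,\Bb,m)$ has the norm
\[
\|\Bf\|_{L_2\CH^0}+\|r\|_{L_2\CH^1\cap H^1\CH^{-1}}+\|\Bb\|_{L_2H^{s+1/2}}+\|\Bb'\|_{H^{1/4}H^s}+\|m\|_{L_2H^{s+3/2}}.
\]
By the standard trace theorems, $(\Bu,\eta)\in C([0,T],\X)$ for $Z\in\E_T$, and
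\begin{equation}\label{trace}
\sup_{0\le t\le T}\big(\|\Bu\|_{\CH^1}+\|\nabla\eta\|_{H^{s+1}}\big)+\|\nabla\Bu|_\Gamma\|_{H^{1/4}H^s\cap L_2H^{s+1/2}}\leq CD_T(Z).
\end{equation}

\begin{defi}
A \emph{wave of size $\delta$} is a time-independent solution $Z_*=(\Bu_*,p_*,\eta_*)$ of \eqref{flat} such that
\begin{multline*}
\|\Bu_*\|_{\CH^2}+\|p_*\|_{\CH^1}+\|\eta_*\|_{L_\infty}+\|\nabla\eta_*\|_{H^{s+3/2}}\\
+\Big(\sum_j\|(\Bf_e,\BT_e)\|_{C^{s+3}(\overline{Q_j}\times[0,2])}^2\Big)^{1/2}\leq\delta.
\end{multline*}
A pair $z_0=(\Bw_0,\zeta_0)\in\X$ is \emph{admissible} if $(\Bu_*+\Bw_0,\eta_*+\zeta_0)$ satisfies $\CL_2Z=\CN_2(Z)$. This says that the initial velocity in \eqref{NS} is divergence free.
\end{defi}

\begin{rema}\label{rema:exist}
The Nusselt flow is the wave $Z_*=0$. Nontrivial waves are provided by \cite{LT} for $\ka=0$ and by \cite{KT} for small $|\ka|$, in the following form. Let $\gamma\neq0$ and let $l>N/2$ be an integer. Every sufficiently small $(\Bf_e,\BT_e)\in H^{l+3}(\R^N)$ generates a steady solution with $\Bu_*\in H^{l+2}(\Omega)$, $p_*\in H^{l+1}(\Omega)$, $\eta_*\in L_\infty$, and $\nabla\eta_*\in H^{l+3/2}$, and these norms tend to zero with the forcing. For $l\geq s+N$ these are waves of arbitrarily small size.
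\end{rema}

\subsection{Main results}
We use the following hypothesis on $(\ka,g,\sigma)$. It involves neither the wave nor $\gamma$.
\begin{itemize}
\item[(H)] $2\ka^2<5g$, and for $\xi\neq0$ and $\re\la\geq0$ the system $\CL Z=0$, $\Bu|_S=0$ has no nonzero solution of the form $e^{\la t+ix\cdot\xi}(\Bu(y),p(y),\eta)$.
\end{itemize}

\begin{theo}\label{theo:main}
Let $N\geq2$, assume {\rm(H)}, and let $\gamma\neq\ka$. There are $\delta_0,\varepsilon_0,C_0>0$ with the following property. Let $Z_*$ be a wave of size $\delta_0$, and let $z_0$ be admissible with $\|z_0\|_\X\leq\varepsilon_0$. Then \eqref{flat} has exactly one global solution $Z_*+z$, $z=(\Bw,q,\zeta)$, such that $(\Bw,\zeta)|_{t=0}=z_0$ and
\begin{equation}\label{global}
\sup_{T\geq1}\|z\|_{\E_T}\leq C_0\|z_0\|_\X.
\end{equation}
Moreover, $\|(\Bw,\zeta)(t)\|_\X\to0$ as $t\to\infty$.
\end{theo}

\begin{theo}\label{theo:H}
Let $N\geq2$ and $g,\sigma>0$.
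\begin{enumerate}[$(1)$]
\item There is $\ka_0=\ka_0(N,g,\sigma)>0$ such that {\rm(H)} holds for $|\ka|\leq\ka_0$.
\item There is $\sigma_0=\sigma_0(N)$ such that {\rm(H)} holds whenever $\sigma\geq\sigma_0$, $|\ka|\leq13$, and $2\ka^2<5g$.
\item If $2\ka^2>5g$, the Nusselt flow is unstable: there are arbitrarily small admissible data whose solutions leave a fixed neighborhood of $0$ in $\X$.
\end{enumerate}
\end{theo}

Since $\frac52\cot11^\circ<13$, and since $\gamma$ may be chosen freely when there is no forcing, the two theorems give

\begin{coro}
Let $N\geq2$ and $g,\sigma>0$.
\begin{enumerate}[$(1)$]
\item Let $\gamma\neq0$, and let $\ka$ be zero or sufficiently small. The solitary waves of Remark $\ref{rema:exist}$ with $l\geq s+N$ and sufficiently small forcing are asymptotically stable in $\X$.
\item Let $11^\circ\leq\theta<90^\circ$ and $\sigma\geq\sigma_0$. The Nusselt flow is asymptotically stable in $\X$ if $\mathrm{R}<\frac54\cot\theta$, and unstable if $\mathrm{R}>\frac54\cot\theta$.
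\end{enumerate}
\end{coro}

\begin{rema}
We do not treat the two-dimensional waves of \cite{LT} with $\sigma=0$, nor forced waves of the resonant speed $\gamma=\ka$, such as the stationary waves of \cite{ST2}. The constant $\sigma_0$ is not computed.
\end{rema}

The proof of Theorem \ref{theo:main} rests on a result for the linear problem
\begin{equation}\label{linear}
\CL Z=F=(\Bf,r,\Bb,m),\qquad\Bu|_S=0,\qquad(\Bu,\eta)|_{t=0}=Z_0=(\Bu_0,\eta_0).
\end{equation}
Define the $(N-1)\times(N-1)$ matrix
\[
\BA=\frac g3\BI-\frac{2\ka^2}{15}\Be_1\otimes\Be_1.
\]
It is positive definite exactly when $2\ka^2<5g$.

\begin{theo}\label{theo:linear}
Let $F\in\F_T$ and $Z_0\in\X$ satisfy $\di\Bu_0+\ka y\pa_1\eta_0=r|_{t=0}$, and put $M=\|Z_0\|_\X+\|F\|_{\F_T}$. Then \eqref{linear} has a unique solution $Z\in\E_T$, and $\|Z\|_{\E_T}\leq C_TM$. If {\rm(H)} holds, then, with $C$ independent of $T$,
\begin{align}
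\|\bar\Bu+\BA\nabla'\eta\|_{L_2L_2}&\leq CM,\label{flux}\\
D_T(Z)&\leq C\big(M+\|\nabla\eta\|_{L_2L_2}\big).\label{slave}
\end{align}
\end{theo}

\section{Preliminaries}
This section collects the two tools used later: the resolvent estimate without gravity, and estimates of products.

\subsection{The Stokes system without gravity}
For fixed $\xi\in\R^{N-1}$ we consider functions of $y\in(0,1)$ and read $\nabla$ as $(i\xi,\pa_y)$. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and the inner product of $L_2(0,1)$. Put
\[
\|f\|_1=\jx\|f\|+\|\pa_yf\|,\qquad\|r\|_{-1}=\sup\{|(r,f)|\mid\|f\|_1\leq1,\ f(1)=0\},
\]
and $V_\xi=\{\Bu\in H^1(0,1)^N\mid\Bu(0)=0,\ \di\Bu=0\}$. We have, uniformly in $\xi$,
\begin{equation}\label{korn}
\|\Bu\|_1\leq C\|\BD(\Bu)\|\ \ (\Bu\in V_\xi),\qquad\sup|f|^2\leq C(\ell\|f\|^2+\ell^{-1}\|\pa_yf\|^2)\ \ (\ell\geq1).
\end{equation}
The first bound is Korn's inequality in the layer \cite{Beale81}, applied to $\chi(\varepsilon x)e^{ix\cdot\xi}\Bu(y)$ with a cut-off $\chi$ and $\varepsilon\to0$. For $\xi\neq0$ we shall use the test field $\Bpsi\in V_\xi$ with $\psi_N=y^2e^{|\xi|(y-1)}$ and $\Bpsi'=i\xi|\xi|^{-2}\pa_y\psi_N$. It satisfies
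\begin{equation}\label{test}
\psi_N(1)=1,\qquad\|\Bpsi\|_1\leq C\jx^{3/2}|\xi|^{-1}.
\end{equation}
With $\rho=(1+|\la|+|\xi|^2)^{1/2}$, set
\begin{align*}
\CU&=\CU(\Bu,p)=\rho^2\|\Bu\|+\rho\|\pa_y\Bu\|+\|\pa_y^2\Bu\|+\|p\|_1,\\
\CF_0&=\|\Bf\|+\|r\|_1+|\la|\|r\|_{-1}+\rho^{1/2}|\Bb'|+\jx^{1/2}|b_N|.
\end{align*}

The next lemma is the $L_2$ form of the exponential stability in \cite{Abels,Saito}. What matters is that $(\la,\xi)=(0,0)$ is allowed. We include a proof because we need it for each $\xi$.

\begin{lemm}\label{lemm:stokes}
There is $\la_0>0$ such that, for $\re\la\geq-\la_0$ and all $\xi$, the problem
\[
\la\Bu-\Di\BT(\Bu,p)=\Bf,\quad\di\Bu=r,\quad\BT(\Bu,p)\Be_N|_{y=1}=\Bb,\quad\Bu(0)=0
\]
has a unique solution, and $\CU\leq C\CF_0$.
\end{lemm}

\begin{proof}
Solve $\pa_y^2\vartheta-|\xi|^2\vartheta=r$ with $\vartheta(1)=\pa_y\vartheta(0)=0$. Testing with $\vartheta$ gives $\|\nabla\vartheta\|\leq C\|r\|_{-1}\leq C\jx^{-1}\|r\|$. Also $\pa_y^2\nabla\vartheta=\nabla r+|\xi|^2\nabla\vartheta$. Hence $\CU(\nabla\vartheta,0)\leq C\CF_0$, and $\mathbf a=i\xi\vartheta(0)$ satisfies $\rho^{3/2}|\mathbf a|\leq C\CF_0$. With $\chi=ye^{-\rho y}$, the field
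\[
\Bu_1=\nabla\vartheta+(-\mathbf a\,\pa_y\chi,\ i\xi\cdot\mathbf a\,\chi)
\]
has divergence $r$, vanishes at $y=0$, and obeys $\CU(\Bu_1,0)\leq C\CF_0$. Subtracting $\Bu_1$ from $\Bu$, and then a multiple of $e^{-\jx(1-y)}$ from $p$, we may assume $r=0$ and $b_N=0$.

By \eqref{korn}, if $\la_0$ is small, then for $\Bu\in V_\xi$
\[
\big|\la\|\Bu\|^2+\tfrac12\|\BD(\Bu)\|^2\big|\geq C^{-1}(\rho\|\Bu\|+\|\pa_y\Bu\|)^2,
\]
while $|(\Bf,\Bu)|+|\Bb||\Bu(1)|\leq C\CF_0\rho^{-1}(\rho\|\Bu\|+\|\pa_y\Bu\|)$. The Lax--Milgram theorem gives a unique weak solution, with $\rho^2\|\Bu\|+\rho\|\pa_y\Bu\|\leq C\CF_0$. It has a unique pressure $p\in L_2$, since $\di$ maps $\{\Bu\in H^1\mid\Bu(0)=0\}$ onto $L_2$.

Now $\pa_y^2u_N=-i\xi\cdot\pa_y\Bu'$, so the equations give
\[
\|\pa_y^2u_N\|+\|\pa_yp\|+\|i\xi p-\pa_y^2\Bu'\|\leq C\CF_0,\qquad p(1)=-2i\xi\cdot\Bu'(1).
\]
This bounds $\|p\|$ if $|\xi|\leq1$. If $|\xi|\geq1$, divide $(0,1)$ into intervals of length comparable to $|\xi|^{-1}$. On each of them, test $i\xi p-\pa_y^2\Bu'$ with a bump function and use Poincar\'e's inequality for $p$. Summation yields
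\[
|\xi|\|p\|\leq C\big(\|\pa_yp\|+|\xi|\|\pa_y\Bu\|+\|i\xi p-\pa_y^2\Bu'\|\big)\leq C\CF_0.
\]
The bound for $\pa_y^2\Bu'$ follows.
\end{proof}

\subsection{Products}
For an integer $l\geq s$ and a function $a(x,t)$ that is locally $H^l$ in $x$, put
\[
\|a\|_{M^l}=\sup_{t,j}\|a(t)\|_{H^l(Q_j)},\qquad\|a\|_{K^l}=\|a\|_{M^l}+\sup_j\|a\|_{L_2H^l(Q_j)}.
\]

\begin{lemm}\label{lemm:prod}
Let $B$ be $H^\alpha$ with $0\leq\alpha\leq l$, or $\CH^0$, or, if $l\geq s+1$, $\CH^1$. Let $X_*$ be independent of $t$. Then
\begin{gather*}
\|aX\|_{L_2B}\leq C\|a\|_{M^l}\|X\|_{L_2B},\qquad\|aX_*\|_{L_2B}\leq C\|a\|_{K^l}\|X_*\|_B,\\
\|aX\|_{H^{1/4}H^s}\leq C\big(\|a\|_{M^s}+\|\pa_ta\|_{L_2H^s}\big)\|X\|_{H^{1/4}H^s}.
\end{gather*}
\end{lemm}

\begin{proof}
For integers $0\leq\alpha\leq l$ one has $\|aX\|_{H^\alpha(Q_j)}\leq C\|a\|_{H^l(Q_j)}\|X\|_{H^\alpha(Q_j)}$. Square this, integrate in $t$ (and $y$), and sum over $j$. Interpolation in $X$ gives the remaining $\alpha$. For the last estimate, extend $a$ by constants outside $[0,T]$. As a multiplier on $H^s$ it is bounded and $\frac12$-H\"older continuous in $t$, so the claim follows from the difference-quotient norm of $H^{1/4}(\R,H^s)$.
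\end{proof}

\section{The resolvent problem with gravity}
In this section we estimate solutions of
\begin{equation}\label{res}
\left\{\begin{aligned}
\la\Bu-\Di\BT(\Bu,p)&=\Bf-\Bf_1,\qquad\di\Bu=r-i\ka y\xi_1\eta,\\
\BT(\Bu,p)\Be_N|_{y=1}+\sigma|\xi|^2\eta\Be_N&=\Bb,\qquad\Bu(0)=0,\\
(\la+i\ka\xi_1/2)\eta-u_N(1)&=m,
\end{aligned}\right.
\end{equation}
where $\eta\in\mathbb C$ and
\[
\Bf_1=iU\xi_1\Bu+\ka\big[y(\la+iU\xi_1+|\xi|^2)\eta+(1-y)u_N\big]\Be_1+\nabla(g\eta-i\ka y\xi_1\eta).
\]
This is $\CL Z=F$ on the Fourier--Laplace side for $\gamma=0$. By Lemma \ref{lemm:stokes}, for $\re\la\geq-\la_0$ it is a compact perturbation of an invertible problem. Hence uniqueness implies existence. Put $\CF=\CF_0+\jx^{3/2}|m|$ and $\tilde\la=\la+i\ka\xi_1$.

\begin{lemm}\label{lemm:low}
Let $g,\sigma\geq0$ and $\ka\in\R$. For small $|\xi|$ and $\re\la\geq-\la_0$, every solution of \eqref{res} satisfies
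\begin{align}
\CU+|\la\eta|&\leq C(\CF+|\xi||\eta|),\label{low1}\\
|\tilde\la\eta|+|\bar\Bu+i\eta\BA\xi|&\leq C(\CF+|\xi|^2|\eta|),\label{low2}\\
|(\tilde\la+\BA\xi\cdot\xi)\eta|&\leq C(\CF+|\xi|^3|\eta|).\label{low3}
\end{align}
\end{lemm}

\begin{proof}
Integrating the divergence equation, we obtain
\begin{equation}\label{lowmass}
u_N=-\tfrac i2\ka\xi_1\eta y^2+\int_0^y(r-i\xi\cdot\Bu'),\qquad\tilde\la\eta+i\xi\cdot\bar\Bu=m+\int_0^1r.
\end{equation}
Thus $\|u_N\|+|\la\eta|\leq C(\CF+|\xi||\eta|+|\xi|\|\Bu\|)$. For $|\xi|\leq1$, Lemma \ref{lemm:stokes} gives
\[
\CU\leq C\big(\CF+|\xi|\|\Bu\|+\|u_N\|+|\la\eta|+|\xi||\eta|\big).
\]
For small $|\xi|$ the term $|\xi|\|\Bu\|$ is absorbed, which proves \eqref{low1}.

Let $\CG=\CF+|\xi|^2|\eta|$. By \eqref{low1} we have $|\xi|\CU\leq C\CG$ and
\[
\|\la\Bu\|\leq C|\la|\rho^{-2}(\CF+|\xi||\eta|)\leq C(\CF+|\xi||\la\eta|)\leq C\CG.
\]
By \eqref{lowmass}, $\la\eta=-i\ka\xi_1\eta+O(\CG)$ and $u_N=-\frac i2\ka\xi_1\eta y^2+O(\CG)$. Insert these in the horizontal momentum equations and use $y-y\phi+(1-y)y^2/2=\phi$. This gives, in $L_2(0,1)$,
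\[
-\pa_y^2\Bu'=i\eta(\ka^2\xi_1\phi\,\Be_1-g\xi)+O(\CG).
\]
Moreover, $\pa_y\Bu'(1)=\Bb'-i\xi u_N(1)=O(\CG)$. Since $-\pa_y^2\phi=1$ and $\phi(0)=\pa_y\phi(1)=0$,
\[
\bar\Bu=\tfrac12\pa_y\Bu'(1)-\int_0^1\phi\,\pa_y^2\Bu'\,dy=-i\eta\BA\xi+O(\CG).
\]
Here we used $\int_0^1\phi=\frac13$ and $\int_0^1\phi^2=\frac2{15}$. This proves \eqref{low2}, and \eqref{low3} follows from the second identity in \eqref{lowmass}.
\end{proof}

\begin{lemm}\label{lemm:res}
Let $g,\sigma>0$ and $\ka\in\R$. There is $\nu_0>0$ such that \eqref{res} is uniquely solvable for $\xi\neq0$ and $\re\la\geq\nu_0$, with
\begin{equation}\label{full}
\CU+\jx^{3/2}(|\la|+\jx)|\eta|\leq C\CF.
\end{equation}
Under {\rm(H)} this holds for every $\nu_0>0$, with $C$ depending on $\nu_0$. In that case, uniformly in $\xi\neq0$ and $\re\la\geq0$,
\begin{equation}\label{unif}
|\xi|\|\Bu\|+|\xi|^2\jx^{1/2}|\eta|+\jx^{3/2}|\tilde\la\eta|+|\bar\Bu+i\eta\BA\xi|\leq C\CF.
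\end{equation}
\end{lemm}

\begin{proof}
{\bf Step 1.} Let $|\xi|\leq k_1$ with $k_1$ small. For large $|\la|$, \eqref{full} follows from \eqref{low1}. Under (H) and for $\re\la\geq0$, we have $|\tilde\la+\BA\xi\cdot\xi|\geq C^{-1}|\xi|^2$. Hence \eqref{low3} gives $|\xi|^2|\eta|\leq C\CF$. Now \eqref{low1} and \eqref{low2} give \eqref{unif}. They also give \eqref{full}, because $|\tilde\la|\geq\re\la$.

{\bf Step 2.} Let $|\xi|\geq k_1$ and $\re\la\geq0$. We prove \eqref{full} for large $|\la|+|\xi|$, without using (H). First omit $\Bf_1$ and $i\ka y\xi_1\eta$ from \eqref{res}. Let $\Bu^1$ and $\Bu^\sharp$ be given by Lemma \ref{lemm:stokes} for the data $(\Bf,r,\Bb)$ and $(0,0,\Be_N)$, and put $n=u_N^\sharp(1)$. Then $\Bu=\Bu^1-\sigma|\xi|^2\eta\Bu^\sharp$ and
\[
\Lambda\eta=m+u_N^1(1),\qquad\Lambda=\la+i\ka\xi_1/2+\sigma|\xi|^2n.
\]
Lemma \ref{lemm:stokes} and \eqref{korn} yield $|u_N^1(1)|\leq C\rho^{-3/2}\CF$ and $|n|\leq C\jx^{-1}$. So $|\Lambda|\geq|\la|/2$ if $|\la|\geq C'|\xi|$ with $C'$ large. If $|\la|\leq C'|\xi|$, we use
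\[
\la(\Bu^\sharp,\Bv)+\tfrac12(\BD(\Bu^\sharp),\BD(\Bv))=\overline{v_N(1)}\qquad(\Bv\in V_\xi).
\]
The choice $\Bv=\Bpsi$ gives $1\leq C|\xi|^{1/2}\|\Bu^\sharp\|_1$ by \eqref{test}. The choice $\Bv=\Bu^\sharp$ then gives $\re n\geq C^{-1}|\xi|^{-1}$, so $\re\Lambda\geq C^{-1}|\xi|$. In both cases $|\Lambda|\geq C^{-1}(|\la|+\jx)$, and \eqref{full} follows for the reduced problem.

The omitted terms increase $\CF$ by at most $C(\jx\|\Bu\|+|\la\eta|+\jx^2|\eta|)$. The last equation of \eqref{res} gives $|\la\eta|\leq|m|+C\rho^{-3/2}\CU+C|\xi||\eta|$. Thus the increase is at most $C(\CF+\rho^{-1}\CU+\jx^2|\eta|)$. The last two terms are absorbed by the left side of \eqref{full} when $|\la|+|\xi|$ is large.

{\bf Step 3.} The remaining $(\la,\xi)$ with $\re\la\geq0$ lie in a compact set on which $\xi\neq0$. This set misses $\re\la\geq\nu_0$ for large $\nu_0$. Under (H), \eqref{res} is invertible on it, and \eqref{full} holds there by continuity. Finally, \eqref{full} implies \eqref{unif} for $|\xi|\geq k_1$.
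\end{proof}

\section{Proof of Theorem \ref{theo:linear}}
We now transfer the estimates of the last two sections to the evolution problem.

{\bf Step 1.} We remove the initial data. Let $\Bu^0$ solve the heat equation with initial value $\Bu_0$, the Dirichlet condition on $S$, and the Neumann condition on $\Gamma$. Let $\chi(t)$ be smooth with $\chi(0)=1$ and $\chi=0$ for $t\geq1$. Then
\[
Z^0=\chi(t)(\Bu^0,0,e^{-t\langle D\rangle}\eta_0)\quad\text{satisfies}\quad\|Z^0\|_{\E_T}+\|\CL Z^0\|_{\F_T}\leq C\|Z_0\|_\X,
\]
by \eqref{divG} and \eqref{trace}. Subtracting $Z^0$, we may assume $Z_0=0$ and $r|_{t=0}=0$.

{\bf Step 2.} We construct the solution. Extend $\Bf,\Bb,m$ by zero outside $(0,T)$. Extend $r$ evenly about $t=T$, and by zero outside $(0,2T)$. These extensions are bounded uniformly in $T$, since indicator functions of half-lines are multipliers on $H^{1/4}(\R,H^s)$. The Fourier--Laplace transform leads to \eqref{res} with $\la-i\gamma\xi_1$ in place of $\la$. This shift changes $\CU$, $\CF$, and $|\la|+\jx$ only by bounded factors. By the theorems of Plancherel and Paley--Wiener,
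\[
\sup_{\nu>0}\int_{\re\la=\nu}\int_{\R^{N-1}}\jx^{2s}\CF^2\,d\xi\,|d\la|\leq CM^2.
\]
The solution of \eqref{res} is holomorphic in $\la$ for $\re\la>\nu_0$. By \eqref{full} it is the transform of a solution $Z$ of $\CL Z=F$ which vanishes for $t<0$ and satisfies $\|Z\|_{\E_T}\leq C_TM$.

For uniqueness, let $Z\in\E_T$ solve \eqref{linear} with zero data. Extend it evenly about $T$ and by zero outside $(0,2T)$. Then $\CL Z$ is supported in $t\geq T$. The transform of $Z$ solves \eqref{res}, so $Z$ is the solution just constructed for the datum $\CL Z$. By translation invariance it vanishes for $t<T$.

{\bf Step 3.} Assume (H). Integrate \eqref{unif} over $\re\la=\nu$ and let $\nu\to0$. We obtain
\begin{multline*}
\|\nabla'\Bu\|_{L_2\CH^0}+\|\nabla^2\eta\|_{L_2H^{s+1/2}}\\
+\|(\pa_t+c_*\pa_1)\eta\|_{L_2H^{s+3/2}}+\|\bar\Bu+\BA\nabla'\eta\|_{L_2H^s}\leq CM.
\end{multline*}
This contains \eqref{flux}. Together with $\pa_yu_N=r-\ka y\pa_1\eta-\di'\Bu'$, it gives on $(0,T)$
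\begin{equation}\label{aux}
\|(\nabla'\Bu,u_N)\|_{L_2\CH^0}+\|(\pa_t\eta,\nabla\eta)\|_{L_2H^{s+3/2}}\leq C(M+\|\nabla\eta\|_{L_2L_2}).
\end{equation}

Regard the first three equations of \eqref{linear} as the Stokes system without gravity,
\[
\pa_t\Bu-\Di\BT(\Bu,p)=\tilde\Bf,\qquad\di\Bu=\tilde r,\qquad\BT(\Bu,p)\Be_N|_\Gamma=\tilde\Bb.
\]
The norm $\|(\tilde\Bf,\tilde r,\tilde\Bb,0)\|_{\F_T}$ is bounded by a multiple of the right side of \eqref{aux}. Repeat Step 2 for this system, using Lemma \ref{lemm:stokes}, which is uniform up to $\re\la=0$. It yields
\[
\|\Bu\|_{H^1\CH^0\cap L_2\CH^2}+\|p\|_{L_2\CH^1}\leq C\|(\tilde\Bf,\tilde r,\tilde\Bb,0)\|_{\F_T}
\]
with $C$ independent of $T$. This proves \eqref{slave} and Theorem \ref{theo:linear}. \qed

\section{Proof of Theorem \ref{theo:main}}
Let $Z_*$ be a wave of size $\delta$. The perturbation $z=(\Bw,q,\zeta)$ has to solve
\begin{equation}\label{pert}
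\CL z=\CN(Z_*+z)-\CN(Z_*),\qquad(\Bw,\zeta)|_{t=0}=z_0.
\end{equation}
We begin with the right-hand side. The last term in the norm of $\E_T$ is what makes the following estimate uniform in $T$.

\begin{lemm}\label{lemm:nonl}
Let $z_1,z_2\in\E_T$ and $Z_i=Z_*+z_i=(\Bu_i,p_i,\eta_i)$. Put $d=\|z_1-z_2\|_{\E_T}$, and suppose that $\varrho=\delta+\|z_1\|_{\E_T}+\|z_2\|_{\E_T}$ is small. Then
\[
\|\CN(Z_1)-\CN(Z_2)\|_{\F_T}+\|\eta_1\bar\Bu_1-\eta_2\bar\Bu_2\|_{L_2L_2}\leq C\varrho d.
\]
\end{lemm}

\begin{proof}
Subscripts $1,2,*$ denote evaluation at $Z_1,Z_2,Z_*$. Powers of $y$ are harmless and are ignored. By definition of the norms, $\|\eta_i\|_{M^{s+2}}\leq C\varrho$ and $\|\eta_1-\eta_2\|_{K^{s+2}}\leq Cd$. For $l\geq s$ the space $H^l(Q_j)$ is an algebra on which smooth functions act. Since $\pa_t\eta_*=0$, the mean value formula gives
\begin{equation}\label{coef}
\begin{aligned}
\|a_i\|_{M^{s+1}}+\|\pa_ta_i\|_{L_2H^s}&\leq C\varrho,\\
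\|a_1-a_2\|_{K^{s+1}}+\|\pa_t(a_1-a_2)\|_{L_2H^s}&\leq Cd.
\end{aligned}
\end{equation}
The same holds for $b$, with $C$ in place of $C\varrho$.

Say that a quantity $X$ is \emph{of class $B$} if
\[
\|X_*\|_B+\|X_i-X_*\|_{L_2B}\leq C\varrho,\qquad\|X_1-X_2\|_{L_2B}\leq Cd.
\]
Call it \emph{small} if the last bound holds with $C\varrho d$. Write
\begin{equation}\label{split}
a_1X_1-a_2X_2=a_1(X_1-X_2)+(a_1-a_2)(X_2-X_*)+(a_1-a_2)X_*.
\end{equation}
Let $B\in\{\CH^0,\CH^1,H^{s+1/2}\}$. By Lemma \ref{lemm:prod} and \eqref{coef}, this difference is bounded by $C\varrho d$ in $L_2B$ if $X$ is of class $B$. The same is true for $bX$ if $X$ is also small. In particular, the estimate for $\eta\bar\Bu$ follows.

{\bf The forcing terms.} We have
\[
\Bf_e(x,h_1y)-\Bf_e(x,h_2y)=(\eta_1-\eta_2)\,y\int_0^1\pa_Y\Bf_e\big(x,(h_2+\tau(h_1-h_2))y\big)\,d\tau.
\]
The $H^{s+1}(Q_j)$ norm of the integral is at most $C\|\Bf_e\|_{C^{s+3}(\overline{Q_j}\times[0,2])}$, uniformly in $t$ and $y$. Summing the squares over $j$ bounds the difference by $C\delta d$ in $L_2\CH^0$. In the same way, $\BT_e(x,h)$ is small of class $H^{s+1}$. The time derivative of its difference is
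\[
\pa_Y\BT_e(x,h_1)\pa_t(\eta_1-\eta_2)+\big(\pa_Y\BT_e(x,h_1)-\pa_Y\BT_e(x,h_2)\big)\pa_t\eta_2,
\]
which is bounded by $C\delta d$ in $L_2H^s$.

{\bf Estimate of $\CN_1$.} Each $X$ in \eqref{N1} is of class $\CH^0$. The space $B_0=L_\infty((0,1),H^s)$ contains $\CH^1$ and multiplies $\CH^0$. For $W\in\{\Bu,\nabla^2\eta\}$,
\begin{multline*}
\|W_1\nabla\Bu_1-W_2\nabla\Bu_2\|_{L_2\CH^0}\\
\leq C\|W_1-W_2\|_{L_2B_0}\|\Bu_1\|_{L_\infty\CH^1}+C\|W_2\|_{L_\infty B_0}\|\Bu_1-\Bu_2\|_{L_2\CH^1}\leq C\varrho d.
\end{multline*}
For $W=\pa_t\eta$, interchange $L_\infty$ and $L_2$ in the second term. Thus $W\nabla\Bu$ is small of class $\CH^0$.

{\bf Estimate of $\CN_2$.} We have $\di\BG=\eta\di'\Bu'-y\nabla'\eta\cdot\pa_y\Bu'$, and $\nabla\Bu$, $\nabla\eta$ are of class $\CH^1$. This gives the bound in $L_2\CH^1$. By \eqref{divG}, it remains to estimate $\pa_t\BG$ and $\pa_t((h^2-1)\pa_1\eta)$ in $L_2\CH^0$. They consist of terms $aX$ with $X\in\{\pa_t\Bu,\pa_t\eta,\nabla\pa_t\eta\}$, and of products of $\Bu$ with $\pa_t\eta$ or $\nabla\pa_t\eta$. These are treated as in $\CN_1$.

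{\bf Estimate of $\CN_3$.} Each $X$ in \eqref{N3} is of class $H^{s+1/2}$, which gives the bound in $L_2H^{s+1/2}$. The horizontal components must also be bounded in $H^{1/4}H^s$, and there $X$ is $\nabla\Bu|_\Gamma$, $\nabla\eta$, or $\BT_e(x,h)$. For the first two terms of \eqref{split}, use the last estimate of Lemma \ref{lemm:prod} with \eqref{coef}, \eqref{trace}, and $H^1H^s\subset H^{1/4}H^s$. The third term is bounded by $C\varrho d$ even in $H^1H^s$.

{\bf Estimate of $\CN_4$.} For $(h^2-1)\pa_1\eta$, use \eqref{split} and Lemma \ref{lemm:prod} with $l=s+2$. Expand the difference of $\Bu'\cdot\nabla'\eta$ bilinearly. The terms containing $\Bu_*$ or $\nabla\eta_*$ are bounded because $H^{s+3/2}$ is an algebra. For the other terms use
\[
\|f_1f_2\|_{H^{s+3/2}}\leq C\big(\|f_1\|_{L_\infty}\|f_2\|_{H^{s+3/2}}+\|f_2\|_{L_\infty}\|f_1\|_{H^{s+3/2}}\big).\qedhere
\]
\end{proof}

The next lemma needs neither (H) nor $\gamma\neq\ka$.

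\begin{lemm}\label{lemm:local}
There are $\varrho_1,\varepsilon_1,C_1>0$ such that, for $\delta\leq\varrho_1$ and admissible $z_0$ with $\|z_0\|_\X\leq\varepsilon_1$, \eqref{pert} has exactly one solution with $\|z\|_{\E_1}\leq\varrho_1$. It depends Lipschitz continuously on $z_0$, and $\|z\|_{\E_1}\leq C_1\|z_0\|_\X$.
\end{lemm}

\begin{proof}
Consider the set of $\tilde z\in\E_1$ with initial value $z_0$ and $\|\tilde z\|_{\E_1}\leq\varrho_1$. It is closed, and it is nonempty by Step 1 of Section 5. As $z_0$ is admissible, $\CN(Z_*+\tilde z)-\CN(Z_*)$ and $z_0$ satisfy the compatibility condition of Theorem \ref{theo:linear}. By that theorem and Lemma \ref{lemm:nonl}, solving the linear problem defines a contraction of this set into itself, if first $\varrho_1$ and then $\varepsilon_1$ are chosen small. The same two estimates give the remaining assertions.
\end{proof}

From now on assume (H) and $c_*\neq0$.

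{\bf Step 1.} We derive an entropy identity. Let $z\in\E_T$ solve \eqref{pert}, and suppose that $\delta$ and $\CE=\|z\|_{\E_T}$ are small. Put $\Pi(\alpha,\zeta)=P(\alpha+\zeta)-P(\alpha)$. Subtracting the identities \eqref{mass} for $Z=Z_*+z$ and for $Z_*$, we get
\begin{equation}\label{scalar}
\pa_t\zeta+c_*\pa_1\zeta+\pa_1\big(\Pi(\eta_*,\zeta)\big)-\di'(\BA\nabla'\zeta)=\di'\BR,
\end{equation}
where $\BR=-(\bar\Bw+\BA\nabla'\zeta)-(\eta\bar\Bu-\eta_*\bar\Bu_*)$. By \eqref{flux} and Lemma \ref{lemm:nonl},
\begin{equation}\label{R}
\|\BR\|_{L_2L_2}\leq C\big(\|z_0\|_\X+(\delta+\CE)\CE\big).
\end{equation}

Let $E\in C^2(\R)$ satisfy $E(0)=E'(0)=0$ and $0\leq E''\leq1$. For small $\alpha$ and $\zeta$ define
\[
\Phi(\alpha,\zeta)=\int_0^\zeta E'(\tau)\pa_\tau\Pi(\alpha,\tau)\,d\tau,\qquad
\Theta(\alpha,\zeta)=\frac{\int_0^\zeta E''(\tau)\pa_\alpha\Pi(\alpha,\tau)\,d\tau}{c_*+P'(\alpha)}.
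\]
With constants independent of $E$,
\begin{equation}\label{PhiTheta}
|\Phi|\leq C(|\alpha|+|\zeta|)\zeta^2,\qquad|\Theta|+|\pa_\alpha\Theta|\leq C\zeta^2,\qquad|\pa_\zeta\Theta|\leq C|\zeta|.
\end{equation}
An integration by parts shows $E'\pa_\alpha\Pi-\pa_\alpha\Phi=(c_*+P'(\alpha))\Theta$. For the wave, \eqref{mass} says that $(c_*+P'(\eta_*))\pa_1\eta_*=-\di'\Bj_*$, where $\Bj_*=h_*\bar\Bu_*$. Evaluating $\Pi,\Phi,\Theta$ at $(\eta_*,\zeta)$, we therefore have
\[
E'(\zeta)\pa_1\Pi=\pa_1\Phi-\Theta\di'\Bj_*.
\]
This replaces the slowly decaying function $\eta_*$ by the square integrable flux $\Bj_*$. Multiply \eqref{scalar} by $\varphi(x_1)E'(\zeta)$, where $\varphi$ and its derivatives are bounded, and integrate in $x$:
\begin{multline}\label{entropy}
\frac d{dt}\int\varphi E+\int\varphi E''\BA\nabla'\zeta\cdot\nabla'\zeta-\int\varphi'(c_*E+\Phi)-A_{11}\int\varphi''E\\
=-\int\BR\cdot\nabla'(\varphi E')-\int\Bj_*\cdot\nabla'(\varphi\Theta).
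\end{multline}
Let $V=|\Bj_*|+|\nabla\eta_*|$. Sobolev's inequality on each cube gives $\sum_j\|V\|_{L_\infty(Q_j)}^2\leq C\delta^2$. With \eqref{PhiTheta} we obtain
\begin{equation}\label{source}
\|V\zeta\|_{L_2L_2}\leq C\delta\CE,\qquad|\Bj_*\cdot\nabla'\Theta|\leq C\big(V|\zeta||\nabla\zeta|+V^2\zeta^2\big).
\end{equation}

{\bf Step 2.} We prove an a priori estimate. Take $E=\zeta^2/2$ and
\[
\varphi=2-\operatorname{sgn}(c_*)\tanh(\ell(x_1-x_0)),\qquad\ell=\frac{|c_*|}{4A_{11}},\quad x_0\in\R.
\]
Then $1\leq\varphi\leq3$, $-c_*\varphi'=|c_*\varphi'|$, and $|\varphi''|\leq2\ell|\varphi'|$. The last two terms on the left of \eqref{entropy} are therefore at least
\[
\big(\tfrac14|c_*|-C(\delta+\CE)\big)\int|\varphi'|\zeta^2.
\]
On the right, $|\varphi'\Theta\Bj_*|\leq C\delta|\varphi'|\zeta^2$ is absorbed, and the terms with $\BR$ are handled by Young's inequality. Integrating in time and using \eqref{source}, we find
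\[
\sup_t\|\zeta\|_{L_2}^2+\|\nabla\zeta\|_{L_2L_2}^2+\int_0^T\!\!\int|\varphi'|\zeta^2\leq C\big(\|z_0\|_\X^2+\|\BR\|_{L_2L_2}^2+\delta\CE^2\big).
\]
Since $x_0$ is arbitrary, this bounds $\sup_j\|\zeta\|_{L_2(Q_j\times(0,T))}$ as well. Combining it with \eqref{R}, \eqref{slave}, \eqref{trace}, and Lemma \ref{lemm:nonl} gives
\[
\CE\leq C\|z_0\|_\X+C(\delta^{1/2}+\CE)\CE.
\]
Hence there are $\varrho_2>0$ and $C_0\geq1$, independent of $T$, such that
\begin{equation}\label{apriori}
\delta\leq\varrho_2\ \text{ and }\ \|z\|_{\E_T}\leq\varrho_2\quad\Longrightarrow\quad\|z\|_{\E_T}\leq C_0\|z_0\|_\X.
\end{equation}

{\bf Step 3.} We construct the global solution. Let $\delta_0=\min(\varrho_1,\varrho_2)$, and choose $\varepsilon_0$ with $(1+C_1)C_0\varepsilon_0\leq\min(\varepsilon_1,\delta_0)$. Lemma \ref{lemm:local} and \eqref{apriori} give a solution with $\|z\|_{\E_n}\leq C_0\|z_0\|_\X$ for $n=1$. Suppose this holds for some $n$. The value at $t=n$ is admissible and has norm at most $C_0\varepsilon_0$. Lemma \ref{lemm:local} continues the solution to $(0,n+1)$, with $\|z\|_{\E_{n+1}}\leq(1+C_1)C_0\varepsilon_0\leq\varrho_2$. Then \eqref{apriori} restores the bound. This proves \eqref{global}. Uniqueness follows from Lemma \ref{lemm:local} on successive unit intervals.

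{\bf Step 4.} We prove convergence. By \eqref{global} and \eqref{trace}, applied on $(t,t+1)$,
\[
\|\Bw(t)\|_{\CH^1}+\|\nabla\zeta(t)\|_{H^{s+1}}\to0.
\]
As $\zeta$ is bounded in $L_2$, interpolation gives $\|\zeta(t)\|_{L_\infty}\to0$. It remains to show $\|\zeta(t)\|_{L_2}\to0$. By \eqref{global}, \eqref{R}, and \eqref{source}, the function
\[
J(t)=\int\big(|\BR|^2+|\nabla\zeta|^2+V^2\zeta^2\big)\,dx
\]
is integrable on $(0,\infty)$. Choose $E=E_\varepsilon$ with $E_\varepsilon''=1$ on $[-\varepsilon,\varepsilon]$ and $E_\varepsilon''=0$ outside $[-2\varepsilon,2\varepsilon]$. With $\varphi=1$, \eqref{entropy} and \eqref{source} give $\frac d{dt}\int E_\varepsilon(\zeta)\leq CJ$, where $C$ is independent of $\varepsilon$. For large $t$ we have $E_\varepsilon(\zeta(t))=\zeta(t)^2/2$. Thus, for every $t_0>0$,
\[
\limsup_{t\to\infty}\tfrac12\|\zeta(t)\|_{L_2}^2\leq\int E_\varepsilon(\zeta(t_0))\,dx+C\int_{t_0}^\infty J\,dt.
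\]
Since $E_\varepsilon(\zeta)\leq\min(\zeta^2/2,2\varepsilon|\zeta|)$, the first term tends to $0$ as $\varepsilon\to0$. Letting $t_0\to\infty$ afterwards finishes the proof of Theorem \ref{theo:main}. \qed

\section{Proof of Theorem \ref{theo:H}}
In this section we take $\gamma=0$, which is no restriction. Let $(\Bu,p,\eta)$ solve \eqref{res} with zero data and $k=|\xi|>0$. Put $\Bv=\Bu+\ka y\eta\Be_1\in V_\xi$, $q=p+g\eta$, and $\tau=g+\sigma k^2$. Then \eqref{res} takes its classical form
\begin{equation}\label{OS}
\left\{\begin{aligned}
&(\la+iU\xi_1)\Bv+\ka(1-y)v_N\Be_1-\Di\BT(\Bv,q)=0,\\
&\BT(\Bv,q)\Be_N|_{y=1}=\eta(\ka\Be_1-\tau\Be_N),\qquad(\la+i\ka\xi_1/2)\eta=v_N(1).
\end{aligned}\right.
\end{equation}
Testing with $\Bv$ and taking real parts, we get
\begin{equation}\label{energy}
\re\la\,(\|\Bv\|^2+\tau|\eta|^2)+\tfrac12\|\BD(\Bv)\|^2+\ka\re((1-y)v_N,v_1)=\ka\re\big(\eta\overline{v_1(1)}\big).
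\end{equation}
Note that $\Bv=0$ implies $q=0$, because $\xi\neq0$, and then $\eta=0$.

{\bf Step 1.} We prove (1). For $\ka=0$ and $\re\la\geq0$, \eqref{energy} gives $\Bv=0$, so (H) holds. Steps 1 and 2 in the proof of Lemma \ref{lemm:res} use only $2\ka^2<5g$, and they are uniform for small $|\ka|$. They exclude nonzero solutions outside a fixed compact set of $(\la,\xi)$ on which $\xi\neq0$. On that set, invertibility for $\ka=0$ persists for small $|\ka|$.

{\bf Step 2.} We expand the long-wave eigenvalue, uniformly in $\sigma$. Fix $L\geq1$. In \eqref{OS} put $\eta=1$, $\xi=k\omega$ with $|\omega|=1$, $\la=k\mu$, and $\beta=k\tau$. Regard $k$ and $\beta$ as independent real parameters, and assume $|\ka|,|\beta|\leq L$ and $|\mu|\leq2L$.

Replace $q$ by $q-\tau$. The first equation then has the right side $(-i\beta\omega,0)$, and the traction becomes $\ka\Be_1$. This boundary value problem for $(\Bv,q)$ depends polynomially on the parameters. For $k=0$ it is uniquely solvable for arbitrary data, by solving successively for $v_N$, $q$, and $\Bv'$. It is therefore uniquely solvable for small $|k|$, with smooth dependence on the parameters. Since $v_N(1)=-ik\omega\cdot\bar\Bv$, the last equation of \eqref{OS} reads
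\[
\mu=-i\ka\omega_1/2-i\omega\cdot\bar\Bv,\qquad\bar\Bv=\int_0^1\Bv'\,dy.
\]
For $k=0$ one has $\Bv'=\ka y\Be_1-i\beta\phi\omega$. The right side is then $-i\ka\omega_1-\beta/3$, which does not depend on $\mu$. By the contraction principle, for $|k|\leq k_0(L,N)$ there is exactly one solution $\mu(k,\beta)$ with $|\mu|\leq2L$, and it is smooth in all parameters.

Complex conjugation shows that $\mu(-k,-\beta)=-\overline{\mu(k,\beta)}$. Hence
\[
\re\mu=-\beta/3+k\,e(k,\beta),
\]
where $e$ is smooth and $e(-k,-\beta)=e(k,\beta)$. In particular $e=e(0,0)+O(k^2+\beta^2)$. The case $\beta=0$ corresponds to $g=\sigma=0$, and there \eqref{low3} with $\CF=0$ gives $e(0,0)=\frac2{15}\ka^2\omega_1^2$. Therefore
\begin{equation}\label{expand}
\Big|k^{-2}\re\la-\frac{2\ka^2\omega_1^2}{15}+\frac\tau3\Big|\leq C_{L,N}(k^2+k^2\tau^2).
\end{equation}

{\bf Step 3.} We prove (2). In this step $C$ depends only on $N$. Put
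\[
d_1=|\xi_1|\|v_1\|,\quad d_2=\|\pa_yv_N\|,\quad d_3=\|\pa_yv_1+i\xi_1v_N\|,\quad Q=2d_1^2+2d_2^2+d_3^2.
\]
Then $Q\leq\frac12\|\BD(\Bv)\|^2$. Using $\|f\|\leq\frac2\pi\|\pa_yf\|$ for $f(0)=0$ twice, we get $\|v_1\|^2\leq\frac2\pi d_3\|v_1\|+\frac4{\pi^2}d_1d_2$. Hence
\[
\|v_1\|^2\leq\tfrac4{\pi^2}(d_3^2+2d_1d_2)\leq\tfrac4{\pi^2}\big(Q-\tfrac32d_2^2\big).
\]
Moreover, $|v_N(y)|^2\leq yd_2^2$ gives $\|(1-y)v_N\|^2\leq d_2^2/12$. It follows that
\[
|((1-y)v_N,v_1)|\leq\frac{d_2(Q-\frac32d_2^2)^{1/2}}{\sqrt3\,\pi}\leq\frac Q{3\sqrt2\,\pi},\qquad3\sqrt2\,\pi>13.
\]

Let $|\ka|\leq13$ and $2\ka^2<5g$. Suppose that \eqref{OS} has a nonzero solution with $\re\la\geq0$. By the last inequality, \eqref{energy}, and \eqref{korn}, we have $\|\Bv\|_1\leq C\jx^{-1/2}|\eta|$. So $\eta\neq0$, and we normalize $\eta=1$. Then $|v_N(1)|\leq k\|\Bv\|\leq Ck$, whence $|\la|\leq Ck$. Testing \eqref{OS} with $\Bpsi$ and using \eqref{test}, we obtain
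\[
\tau\leq C\big(|\Bpsi(1)|+\|\Bv\|_1\|\Bpsi\|_1\big)\leq C\jx/k.
\]
In particular $\sigma k^3\leq C\jx$. For large $\sigma$ this forces $k\leq C\sigma^{-1/3}\leq1$ and $k\tau\leq C$. Step 2 thus applies with $L=L(N)$, provided $\sigma$ is large enough. As $\re\la\geq0$, \eqref{expand} first gives $\tau\leq C$. Inserting this bound in \eqref{expand} again, we find
\[
0\leq\Big(\frac{2\ka^2}{15}-\frac g3\Big)+\Big(C-\frac\sigma3\Big)k^2.
\]
This is impossible for $\sigma\geq3C$, and (2) follows.

{\bf Step 4.} We prove (3) by means of the following result of Henry \cite[Theorem 5.1.5]{Henry}. Let $\Psi$ be a continuous map defined near $0$ in a real Banach space, with $\Psi(\mathsf x)=\mathsf M\mathsf x+O(\|\mathsf x\|^2)$, where $\mathsf M$ is bounded, linear, and of spectral radius greater than $1$. Then there are arbitrarily small $\mathsf x$ whose iterates under $\Psi$ leave a fixed neighborhood of $0$.

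Let $Z_*=0$, with no forcing. With $\Bv=h^2U\Be_1+\Bu$, define
\[
\Xi(\Bu,\eta)=\big((h\Bv',\,v_N-y\nabla'\eta\cdot\Bv')-U\Be_1,\ \eta\big).
\]
Since $H^{s+1}$ multiplies $\CH^1$, this is a smooth diffeomorphism between neighborhoods of $0$ in $\X$. The divergence of its first component equals $\CL_2Z-\CN_2(Z)$. Thus $\Xi$ maps the small admissible data onto a neighborhood of $0$ in the closed subspace of $\X$ where the first component is divergence free.

In this chart, let $\Psi$ be the time-one map of Lemma \ref{lemm:local}. Let $\mathsf M$ be the time-one map of $\CL z=0$, conjugated by $D\Xi(0)$. The initial values $\Xi^{-1}(\mathsf x)$ and $D\Xi(0)^{-1}\mathsf x$ differ by $O(\|\mathsf x\|^2)$, and $\|\CN(z)\|_{\F_1}=O(\|\mathsf x\|^2)$ by Lemma \ref{lemm:nonl}. Theorem \ref{theo:linear} therefore gives $\Psi(\mathsf x)=\mathsf M\mathsf x+O(\|\mathsf x\|^2)$.

Let $2\ka^2>5g$. By \eqref{expand}, there are $\nu>0$ and a small ball of frequencies $\xi$, centered on the positive $\xi_1$-axis, on which the modes of Step 2 satisfy $\re\la\geq\nu$. Superpose these modes and their complex conjugates. This yields a nonzero real solution of $\CL z=0$ with $\|\zeta(t)\|_{L_2}\geq e^{\nu t}\|\zeta(0)\|_{L_2}>0$. So the spectral radius of $\mathsf M$ is at least $e^\nu$, and (3) follows. \qed

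\appendix
\section{}
Here we derive \eqref{flat} and \eqref{mass}. Under $Y=hy$, the derivatives in \eqref{NS} become
\[
\pa_j^h=\pa_j-yh^{-1}(\pa_j\eta)\pa_y\quad(j=t,1,\dots,N-1),\qquad\pa_N^h=h^{-1}\pa_y.
\]
A superscript $h$ marks operators formed with these derivatives. In the original variables, the first term of \eqref{ansatz} is $\ka(hY-Y^2/2)\Be_1$, and the gradient of its first component is $\ka(Y\nabla'\eta,h-Y)$.

{\bf The momentum equation} becomes
\begin{align*}
&\big(\pa_t^h+(h^2U-\gamma)\pa_1^h+\Bu\cdot\nabla^h\big)\Bu-\Di^h(\BD^h(\Bu)-p\BI)+g\nabla\eta-\ka(hy\nabla'\pa_1\eta,\pa_1\eta)\\
&\quad+\ka h\big[y\big(\pa_t\eta+(h^2U-\gamma)\pa_1\eta+\Bu'\cdot\nabla'\eta-\Delta\eta\big)+(1-y)u_N\big]\Be_1=\Bf_e(x,hy).
\end{align*}
The linear part of the left side is $\CL_1Z$, and the remaining terms have the forms \eqref{N1}.

{\bf The divergence equation}, multiplied by $h$, becomes
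\[
\di\Bu+\di\BG+\ka h^2y\pa_1\eta=0.
\]

{\bf The stress condition} is split into its tangential and normal parts. On $\Gamma$ put
\[
\mathbf S=\BD^h(\Bu)+\ka h(\Be_1\otimes\nabla\eta+\nabla\eta\otimes\Be_1)-\BT_e(x,h).
\]
The condition is equivalent to
\[
\mathbf S\Bn\cdot(\Be_j+(\pa_j\eta)\Be_N)=0\quad(j<N),\qquad|\Bn|^{-2}\mathbf S\Bn\cdot\Bn-p-\sigma H(\eta)=0.
\]
Since $(\Be_1\otimes\nabla\eta+\nabla\eta\otimes\Be_1)\Be_N=0$, these expressions equal $\CL_3Z$ plus terms of the forms \eqref{N3}.

{\bf The kinematic condition} becomes
\[
\pa_t\eta+(\ka h^2/2-\gamma)\pa_1\eta+\Bu'\cdot\nabla'\eta-u_N=0\quad\text{on $\Gamma$.}
\]
Adding the integral of the divergence equation over $0<y<1$ gives \eqref{mass}.

\end{document}
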